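\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbf E}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
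\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf Relations in the Chow ring\smallskip\\
of the moduli space of Higgs bundles}

\bigskip

\noindent Fix a smooth complex projective curve $C$ of genus $g\ge2$, and
coprime integers $r\ge2$ and $d$. The stable Higgs bundles $(E,\phi)$,
where $E$ has rank $r$ and degree $d$ and $\phi\in H^0(\End E\otimes K)$,
are parametrized by a smooth symplectic variety $\HH_d$. This paper is
about the relations in the rational Chow ring of $\HH_d$.

In cohomology, Hausel and Thaddeus \cite{ht} found all the relations for
$r=2$. Their relations are homogeneous for a second grading, in which the
K\"unneth components of the $j$th Chern character have weight $j$. This
remains true in every rank \cite{shende}, and by the $P=W$ theorem
\cite{ms,hmms} the grading splits the perverse filtration of the Hitchin
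map. It is also known that the relations do not depend on $d$
\cite{dcmsz}. These facts were obtained through the character variety or
through characteristic $p$, and neither route gives information about
rational equivalence over $\C$. For algebraic cycles, the comparisons
between different degrees known so far are additive \cite{hpl2,msy}.

Our first theorem is that both facts hold in the Chow ring, for every
curve and every rank. Thus the Chow ring of $\HH_d$ is independent of $d$,
and it has a second multiplicative grading, which satisfies the hard
Lefschetz theorem. On a smooth Hitchin fiber this grading becomes
Beauville's decomposition of the Chow ring of an abelian variety
\cite{b1}. It is therefore a form, for the Hitchin system, of the
splitting he proposed for compact symplectic varieties \cite{b3}.

Our second theorem says which relations in cohomology are also relations
in the Chow ring. There is a single obstruction, the Ceresa cycle of $C$.
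If it is torsion, as it is for hyperelliptic curves, then every relation
lifts, and the lifts generate all the relations there are. The Chow ring is
then determined by the cohomology ring and the Chow rings of the powers of
$C$; in rank 2 it can be read off from \cite{ht}. If the Ceresa cycle is not
torsion, some relation fails. For a very general curve of genus at least 4,
even a relation between Chern classes of the tangent bundle fails, so the
statement of the Beauville--Voisin conjecture is false for Hitchin's
original moduli space.

These theorems compare relations with each other. They do not list the
relations in closed form for $r>2$, and no such list is used.

The paper is arranged as follows. Section \ref{prelim} collects the
results we quote, and \S\ref{state} states the theorems. In \S\ref{pole}
the Higgs field acquires a pole with generic residue at a variable point.
Relations can be transferred to the resulting moduli space, where
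elementary modifications provide a lattice of symmetries. In
\S\ref{homog} we differentiate the action of this lattice, which proves
the first theorem. The second needs two preparations: \S\ref{chains} shows
that integrating universal classes over a fixed component of the
$\C^\times$-action gives only tautological cycles on powers of $C$, and
\S\ref{curve} recalls the relations between those cycles. The proof is
completed in \S\ref{lift} and \S\ref{fail}. Connections with earlier work
are discussed in \S\ref{other}.

{\em Notation and conventions.} Chow groups and cohomology have rational
coefficients. We put $e=K/(2g-2)\in\CH^1(C)$ and $T=\C^\times$, and write
$u$ for the generator of $\CH^*_T(\mathrm{pt})$. The projection along one
factor $C$ is $\pi$, and $\pr$ denotes other projections that are clear
from the context. On $C^k$, the classes $e_a$ and the diagonals
$\Delta_{ab}$ generate the {\em tautological ring} $R(C^k)$. These rings
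are preserved by pull-back and push-forward along projections. If $\chi$ is
a class on $X\times C$, then $\chi_j$ is its part in codimension $j$, and
$\chi(a)$ is its pull-back to $X\times C^k$ through the $a$th factor.
Motives are contravariant Chow motives, and $\h^1$ is the summand of
$\h(C)$ cut out by $\Delta_{12}-e_1-e_2$.

\section{Preliminaries}\label{prelim}

Let $\E$ be a universal bundle on $\HH_d\times C$. Normalize its Chern
character by putting
\begin{equation}\label{kappa}
\ka=\ch(\E)\,\exp\Bigl(-z-\frac dr\,e\Bigr),\qquad
z=\frac1r\,\pi_*\bigl(c_1(\E)\,e\bigr).
\end{equation}
This does not depend on the choice of $\E$, and
\begin{equation}\label{norm}
\pi_*\ka_1=0,\qquad \pi_*(e\,\ka_1)=0.
\end{equation}
Tensoring by $K$ is an isomorphism $\HH_d\cong\HH_{d+r(2g-2)}$ which
preserves $\ka$.

\begin{thm}[Markman \cite{mark}; see \cite{dcms} for the normalization]
\label{markman}
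The K\"unneth components of the $\ka_j$ generate $H^*(\HH_d)$.
\end{thm}

A $T$-action on a smooth quasi-projective variety is {\em semiprojective}
if its fixed locus is projective and every orbit has a limit at $0$. A
{\em chain} is a sequence of maps of vector bundles $E_i\to E_{i+1}$ on
$C$, almost all zero. Given real numbers $\alpha_i$, its stability is
defined by the slope $\sum(\deg E_i+\alpha_i\rk E_i)/\sum\rk E_i$. The next
statement is due to Hitchin, Simpson, Bia{\l}ynicki-Birula and Kirwan; see
\cite[\S2]{hpl} and \cite[\S3]{ht}.

\begin{thm}\label{bb}
The action of $T$ on $\HH_d$ that scales $\phi$ is semiprojective. Its
fixed locus is a disjoint union of smooth projective moduli spaces $F$ of
chains, stable for the parameter $\alpha_i=-i(2g-2)$, which is not
critical for them. The corresponding Higgs bundle is
$\bigoplus E_i\otimes K^{-i}$. The attracting sets $W_F\to F$ are affine
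bundles, and can be ordered so that the union of each initial segment is
open. The ring $H^*_T(\HH_d)$ injects into $\bigoplus_FH^*(F)[u]$, and its
quotient by $u$ is $H^*(\HH_d)$.
\end{thm}

\begin{thm}[Hoskins--Pepin Lehalleur {\cite[Theorem 1.1 and
appendices]{hpl}}]\label{hpl}
{\rm(i)} The motive $\h(\HH_d)$ is a Chow motive, and is a direct summand
of the motive of a power of $C$.
{\rm(ii)} Let $X$ have a semiprojective $T$-action, and let $X\to\A^1$ be
smooth and equivariant of positive weight. Then the inclusion of any fiber
$X_t$ is an isomorphism on Voevodsky motives. In particular
$\CH^*(X\times Y)\cong\CH^*(X_t\times Y)$ for all smooth $Y$.
\end{thm}

The last result combines Kimura's finite-dimensionality with the
semisimplicity of homological motives of abelian type
\cite{kimura,andre}.

\begin{thm}\label{kimura}
{\rm(i)} $\Sym^k\h^1=0$ for $k>2g$.
{\rm(ii)} Consider motives that are summands of finite sums of Tate twists
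of the $\h(C^k)$. If a morphism between them is injective, surjective or
bijective on cohomology, then it has a left, right or two-sided inverse
respectively.
\end{thm}

\section{Statement of the main results}\label{state}

Since there is no K\"unneth formula for Chow groups, the K\"unneth
components of $\ka$ have to be replaced by correspondences.

Let $Y$ be a smooth projective variety. An {\em expression} on $Y$ is a
finite formal sum $\tau$ of terms $(c;j_1,\dots,j_k)$, where $j_a\ge0$ and
the {\em coefficient} $c$ lies in $\CH^*(C^k\times Y)$. Such a term has
{\em weight} $j_1+\dots+j_k$. For any smooth $X$ and any
$\chi\in\CH^*(X\times C)$, the {\em value} of the term at $\chi$ is
$$\pr_*\bigl(c\,\chi_{j_1}(1)\cdots\chi_{j_k}(k)\bigr)\in\CH^*(X\times Y),$$
and $\tau(\chi)$ is the sum of the values of the terms. Expressions are
multiplied by concatenation. This multiplies values and adds weights. We
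call $\tau$ a {\em relation on $\HH_d$} if $\tau(\ka)=0$ in
$\CH^*(\HH_d\times Y)$.

\begin{thm}\label{main1}
Let $d$ and $d'$ be prime to $r$.

{\rm(a)} Every class in $\CH^*(\HH_d\times Y)$ is the value of an
expression at $\ka$.

{\rm(b)} An expression is a relation on $\HH_d$ if and only if it is a
relation on $\HH_{d'}$.

{\rm(c)} If an expression is a relation, then so is its part of each
weight.
\end{thm}

Write $\CH^i_w$ for the classes of codimension $i$ that are values of
expressions of pure weight $w$. Put $D=\frac12\dim\HH_d$ and
$\theta=-\pi_*\ka_2\in\CH^1_2$.

\begin{cor}\label{cor1}
The Chow ring $\CH^*(\HH_d)=\bigoplus_{i,w}\CH^i_w$ is a bigraded ring,
and as such it is canonically independent of $d$. The grading comes from a
decomposition $\h(\HH_d)=\bigoplus_w\h_w$, whose realization splits the
perverse filtration. For all $i$ and all $k\ge0$, the map
$$\theta^k:\CH^i_{D-k}\longrightarrow\CH^{i+k}_{D+k}$$
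is bijective.
\end{cor}

The comparison with cohomology involves the Gross--Schoen and
Faber--Pandharipande cycles
\begin{align*}
\Gamma&=\Delta_{12}\Delta_{13}-\Delta_{12}e_3-\Delta_{13}e_2
-\Delta_{23}e_1+e_1e_2+e_1e_3+e_2e_3\in\CH^2(C^3),\\
\Phi&=\Delta_{12}e_1-e_1e_2\in\CH^2(C^2).
\end{align*}
Both are homologically trivial. The cycle $\Gamma$ vanishes if and only if
the Ceresa cycle based at $e$ is torsion \cite{zhang}. It vanishes for
hyperelliptic curves \cite{gs}, and is nonzero for very general curves of
genus at least 3 \cite{ceresa}. For smooth $X$, let
$$J(X)=\{\pr_*(Z\cdot\Gamma)\ :\ Z\in\CH^*(X\times C^3)\}.$$
This is an ideal of homologically trivial classes, preserved by pull-back
and proper push-forward.

Call an expression on $C^m$ {\em tautological} if its coefficients lie in
the rings $R(C^{k+m})$. A cycle on $C^m\times Y$ acts on the coefficients
as a correspondence, and so turns an expression on $C^m$ into one on $Y$.

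\begin{thm}\label{main2}
{\rm(a)} If $\tau$ is a tautological expression on $C^m$ and $\tau(\ka)$
is homologically trivial, then $\tau(\ka)\in J(\HH_d\times C^m)$.

{\rm(b)} If $\Gamma=0$, every such $\tau$ is a relation. Moreover every
relation, on any $Y$, is a sum of relations obtained from these by the
action of cycles on $C^m\times Y$.

{\rm(c)} If $\Gamma\ne0$, there is a tautological expression on a point
whose value, in $\CH^4(\HH_d)$ or $\CH^5(\HH_d)$, is homologically trivial
but not zero.
\end{thm}

\section{Higgs bundles with a moving pole}\label{pole}

Choose distinct complex numbers $\xi_1,\dots,\xi_r$ whose sum is zero, but
such that no proper nonempty subset has sum zero. For $d$ prime to $r$,
let $\PP_d\to C\times\A^1$ be the moduli space whose fiber over $(y,t)$
parametrizes the following data:
\begin{itemize}
\item a stable pair $(E,\phi)$ of rank $r$ and degree $d$, with
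$\phi\in H^0(\End E\otimes K(y))$;
\item a full flag in $E_y$, preserved by the residue of $\phi$, such that
the residue acts on the $i$th graded piece $L_i$ by $t\xi_i$.
\end{itemize}
It is closed in the product of $\A^1$ with a flag bundle over the relative
moduli space of stable pairs \cite{nit}.

The map $\PP_d\to C\times\A^1$ is smooth, of relative dimension
$2D+r(r-1)$. Indeed, the obstruction space is dual to the space of
flag-preserving endomorphisms of $(E,\phi)$ \cite{yoko}, which consists of
scalars. So obstructions are detected by the trace of $\phi$, and this is
unobstructed because $\sum\xi_i=0$. Scaling $\phi$ and $t$ together gives a
$T$-action, which is semiprojective because the Hitchin map is proper. Let
$\PP^0_d$ and $\X_d$ be the fibers over $t=0$ and $t=1$. In both of them
the point $y$ varies.

Define $\ka$ on $\PP_d\times C$ by \eqref{kappa}. Write $e_y$ and $K_y$ for
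the pull-backs of $e$ and $K$ by $y:\PP_d\to C$, and put
$$x_i=c_1(L_i)-z-\frac dr\,e_y,\qquad V=\prod_{i<j}(x_i-x_j).$$
The restriction of $\ka$ to the graph of $y$ is then
$\ka(y)=\sum_i\exp x_i$. If $\tau$ is an expression on $C\times Y$, let
$\tau(\ka)_y\in\CH^*(\PP_d\times Y)$ be the restriction of its value to the
graph of $y$.

\begin{lem}\label{compare}
An expression $\tau$ on $C\times Y$ is a relation on $\HH_d$ if and only if
$V\,\tau(\ka)_y$ vanishes on $\X_d\times Y$.
\end{lem}

\begin{proof}
By Theorem \ref{hpl}(ii), this class vanishes on $\X_d\times Y$ if and only
if it vanishes on $\PP^0_d\times Y$. On $\PP^0_d$ the residue is a section
of the bundle of endomorphisms that strictly lower the flag. This bundle
has rank $\binom r2$ and top Chern class $\pm V$. The zero scheme
$\iota:Q\hookrightarrow\PP_d^0$ of the residue is the flag bundle
$\rho:Q\to\HH_d\times C$ of $\E$, which has codimension $\binom r2$. Hence
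$$V\,\tau(\ka)_y=\pm\iota_*\rho^*\tau(\ka),\qquad
\rho_*\iota^*\bigl(V\,\tau(\ka)_y\bigr)=(\rho_*V)\,\tau(\ka)
=\pm r!\,\tau(\ka).$$
The first equation gives one implication and the second gives the other.
\end{proof}

The advantage of $\X_d$ is that stability is automatic there. By the
residue theorem, the eigenvalues of the residue on an invariant subbundle
have sum zero, so there is no proper nonzero invariant subbundle. Also,
since the $\xi_i$ are distinct, $\phi$ splits $E$ into line bundles
$\mathcal L_i$ over the formal neighborhood of $y$, with fibers $L_i$ at
$y$.

For $\la\in\Z^r$, modify $E$ by replacing each $\mathcal L_i$ with
$\mathcal L_i(\la_iy)$. The Higgs field still has a simple pole, with the
same eigenvalues. So if $|\la|=\sum\la_i$ and $d+|\la|$ is prime to $r$, we
obtain an isomorphism $s_\la:\X_d\to\X_{d+|\la|}$ over $C$.

\begin{lem}\label{shift}
Let $\Delta\subset\X_d\times C$ be the graph of $y$. Then
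$s_\la^*\ka=\ka^\la$ and $s_\la^*V=V^\la$, where
\begin{align*}
\ka^\la&=\Bigl(\ka+\sum_i\exp(x_i)\bigl(\exp(\la_i\Delta)-1\bigr)\Bigr)
\exp\Bigl(-\frac{|\la|}r(e+e_y)\Bigr),\\
V^\la&=\prod_{i<j}\bigl(x_i-x_j-(\la_i-\la_j)K_y\bigr).
\end{align*}
\end{lem}

\begin{proof}
In $K$-theory, the modification adds $\sum_i[L_i]([\OO(\la_i\Delta)]-1)$ to
$[\E]$. In particular it adds $|\la|\Delta$ to $c_1(\E)$, hence $|\la|$ to
$d$ and $|\la|e_y/r$ to $z$. Since $e\Delta=e_y\Delta$, this gives the first
formula. The modification also tensors $L_i$ by
$\OO(\la_i\Delta)|_\Delta=K_y^{-\la_i}$, which gives the second.
\end{proof}

\section{Proof that the relations are homogeneous and independent of the
degree}\label{homog}

\begin{proof}[Proof of Theorem \ref{main1}]
For (a), use Theorem \ref{markman} to choose finitely many products
$\ka_{j_1}(1)\cdots\ka_{j_k}(k)$ whose K\"unneth components span
$H^*(\HH_d)$. They define a morphism
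\begin{equation}\label{surj}
q_0:\bigoplus\h(C^k)(k-w)\longrightarrow\h(\HH_d),
\qquad w=j_1+\dots+j_k,
\end{equation}
which is surjective on cohomology. By Theorems \ref{hpl}(i) and
\ref{kimura}(ii) it has a right inverse. So it is surjective on Chow groups
after tensoring with $\h(Y)$.

Now let $\tau$ be a relation on $\HH_d$, with coefficients on $Y$. The
formulas of Lemma \ref{shift} make sense for all $\la\in\Q^r$, and
$$f(\la)=V^\la\,\tau(\ka^\la)\in\CH^*(\X_d\times Y)$$
is a polynomial function of $\la$. If $\la\in\Z^r$ and $|\la|$ is divisible
by $r(2g-2)$, then $\tau$ is a relation on $\HH_{d+|\la|}$, as one sees by
tensoring with a power of $K$. By Lemma \ref{compare}, $V\tau(\ka)$ then
vanishes on $\X_{d+|\la|}\times Y$. Pulling back by $s_\la$ gives
$f(\la)=0$. A polynomial that vanishes on a lattice of full rank is zero.
Therefore $f(\la)=0$ for {\em all} $\la$.

For (b), choose $\la\in\Z^r$ with $|\la|=d'-d$. Since $s_\la$ is an
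isomorphism and $f(\la)=0$, the class $V\tau(\ka)$ vanishes on
$\X_{d'}\times Y$. By Lemma \ref{compare}, $\tau(\ka)$ vanishes on
$\HH_{d'}\times C\times Y$, and hence on $\HH_{d'}\times Y$.

For (c), apply to $f$ the operator
$\partial=\sum_ix_i\,\partial/\partial\la_i|_{\la=0}$. Lemma \ref{shift}
gives
$$\partial V^\la=-\tbinom r2K_yV,\qquad
\partial\ka^\la=\Delta\sum_ix_i\exp x_i-\frac1r\Bigl(\sum_ix_i\Bigr)
(e+e_y)\,\ka.$$
Since $\sum_ix_i^j=j!\,\ka_j(y)$ and $\Delta\ka_j(y)=\Delta\ka_j$, the
second equation says that
\begin{equation}\label{der}
\partial\ka^\la_j=j\,\Delta\,\ka_j-\frac1r\,\ka_1(y)(e+e_y)\,\ka_{j-1}.
\end{equation}
The term of $\partial f$ containing $\partial V^\la$ is a multiple of
$f(0)$, and so vanishes. What remains is $V\tau'(\ka)_y$, where $\tau'$ is
the expression on $C\times Y$ obtained from $\tau$ by the Leibniz rule,
using \eqref{der}. As $\partial f=0$, Lemma \ref{compare} shows that
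$\tau'(\ka)=0$ on $\HH_d\times C\times Y$.

Push this forward along the factor $C$ in which $y$ lies. The first term of
\eqref{der} becomes $j\ka_j$, and the second disappears by \eqref{norm}. So
if $\tau_w$ is the part of $\tau$ of weight $w$, then $\sum_ww\,\tau_w$ is a
relation. By iteration, so is $\sum_ww^n\tau_w$ for every $n\geq0$, and
hence so is each $\tau_w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The first sentence restates the theorem for $Y$ a point. For general $Y$,
the decomposition of $\CH^*(\HH_d\times Y)$ by weight commutes with
correspondences in $Y$. By Yoneda's lemma it comes from a decomposition
$\h(\HH_d)=\bigoplus\h_w$, which is finite by \eqref{surj}.

A product of weight $w$ of K\"unneth components of $\ka$ lies in
$H^*(\h_w)$. Such products span $H^*(\HH_d)$, so those of weight $w$ span
$H^*(\h_w)$. The $P=W$ theorem \cite{ms,hmms} asserts that those of weight
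at most $w$ span the $w$th step of the perverse filtration.

On the Hitchin fibers, $\theta$ is numerically a positive multiple of the
determinant line bundle, so it is relatively ample. By the relative hard
Lefschetz theorem, $\theta^k:\h_{D-k}\to\h_{D+k}(k)$ is bijective on
cohomology. By Theorem \ref{kimura}(ii) it is an isomorphism.
\end{proof}

Here is the comparison with Beauville's decomposition. A smooth Hitchin
fiber is a component of the Picard variety of a spectral curve $p:S\to C$,
and is isogenous to its Jacobian through the $\Q$-divisor $p^*e$. Since
$K_S=r\,p^*K$, Grothendieck--Riemann--Roch gives $\ka=p_*\exp\ell$ on the
fiber, where $\ell$ is the Poincar\'e class normalized by $p^*e$.
Multiplication by $N$ on the Jacobian multiplies $\ell$ by $N$. So
$\CH^i_w$ restricts into the eigenspace of eigenvalue $N^w$.

\section{Integrals over moduli spaces of chains}\label{chains}

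We turn to Theorem \ref{main2}. Let $F$ be one of the moduli spaces in
Theorem \ref{bb}, with universal chain $(\E_i)$. A class on $F\times C^m$
is {\em tautological} if it is pushed forward from a polynomial, on some
$F\times C^{k+m}$, in the $e_a$, the $\Delta_{ab}$, and the components of
the normalized classes $(\ch(\E_i)\exp(-z))(a)$. This section is devoted to
the following statement.

\begin{prop}\label{integral}
The push-forward to $C^m$ of a tautological class on $F\times C^m$ lies in
$R(C^m)$.
\end{prop}

The proof is by wall-crossing, which requires a larger family of moduli
spaces. Call a rational parameter $\alpha$ {\em admissible} if
$\alpha_i-\alpha_{i+1}>2g-2$ for all $i$. For such $\alpha$, the second
hypercohomology of
\begin{equation}\label{complex}
\bigoplus_i\Hom(E_i,E'_i)\longrightarrow\bigoplus_i\Hom(E_i,E'_{i+1})
\end{equation}
vanishes whenever $E$ and $E'$ are semistable of the same slope
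\cite[3.5]{acgps}, \cite[4.6]{gphs}. The semistable chains of given ranks
and degrees therefore form a smooth quotient stack, and it has a projective
moduli space \cite{schmitt}.

Fix a point $p\in C$, and equip each fiber $E_{i,p}$ with a full flag. Let
$L_a$, for $a\in I$, be the graded pieces of all these flags. Give them
rational weights $\ep_a$, decreasing along each flag, and let $\ep(S)$ be
the mean weight of a subset $S\subset I$. A saturated subchain determines
the set $S$ of steps at which it jumps. A flagged $\alpha$-semistable chain
is {\em $\ep$-stable} if $\ep(S)<\ep(I)$ for every proper nonzero subchain
of the same slope. This is stability in the sense of geometric invariant
theory, for the flag bundle relative to the moduli space of chains.

The {\em walls} are the hyperplanes $\ep(S)=\ep(I)$, one for each partition
of $I$ into two nonempty sets. For $\ep$ on no wall, the $\ep$-stable
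flagged chains of given ranks and degrees form a smooth projective variety
$Y(\alpha,\ep)$. It has a universal family, which we normalize by making one
of the $L_a$ trivial.

Let $R_p(C^m)$ be the ring generated by $R(C^m)$ and the pull-backs $p_a$
of the point $p$. A class on $Y(\alpha,\ep)\times C^m$ is {\em
$p$-tautological} if it is pushed forward from a polynomial in the
$\ch_j(\E_i)(a)$, the $c_1(L_a)$, and elements of $R_p(C^{k+m})$. This
notion does not depend on the normalization. Say that $Y(\alpha,\ep)$ is
{\em good} if all such classes push forward into $R_p(C^m)$.

\begin{lem}\label{wall}
Let $\ep_+$ and $\ep_-$ be on opposite sides of a general point $\ep_0$ of
the wall defined by $S$, and close to it. Suppose that the moduli spaces of
$\ep_0$-stable flagged chains of the given slope with index sets $S$ and
$I\setminus S$ are good. Then $Y(\alpha,\ep_+)$ is good if and only if
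$Y(\alpha,\ep_-)$ is.
\end{lem}

\begin{proof}
A strictly $\ep_0$-semistable object has exactly two stable factors, with
index sets $S$ and $I\setminus S$. Modulo scalars, its automorphism group
is $\C^\times$ if it is their direct sum, and is trivial otherwise. Choose
$a\in S$ and $b\notin S$. Then $\C^\times$ acts on
$L=L_a\otimes L_b^{-1}$ with weight $\pm1$.

Form the master space of \cite[\S3]{flips}, the geometric invariant theory
quotient of the bundle $\mathbb P(\OO\oplus L)$ over the
$\ep_0$-semistable locus. It is projective, and it is smooth because the
stabilizers have become trivial. Scaling $L$ gives a $\C^\times$-action on
it. The fixed locus consists of the two divisors $Y(\alpha,\ep_\pm)$, with
normal weights $\pm1$, and the locus $\Sigma$ of direct sums. This is a
finite union of products $Y'\times Y''$ of the moduli spaces assumed to be
good.

Let $\zeta$ be a $p$-tautological class, defined by the same formula on
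all these spaces, and let $s$ be the equivariant parameter. The equivariant
push-forward of $\zeta$ from the master space to $C^m$ is a polynomial in
$s$. Compute it by localization \cite{eg}, expand in powers of $s^{-1}$,
and take the coefficient of $s^{-1}$. The result is
$$\pr_*\zeta|_{Y(\alpha,\ep_+)}-\pr_*\zeta|_{Y(\alpha,\ep_-)}
=\pm\operatorname*{Coeff}_{s^{-1}}\ \pr_*\frac{\zeta|_\Sigma}
{c_{\rm top}(N_\Sigma)}.$$
In $K$-theory, the normal bundle $N_\Sigma$ is minus the direct image of
the complexes \eqref{complex} between the two factors, in both directions,
with corrections $L_a^{-1}L_b$ at $p$ coming from the flags. By
Grothendieck--Riemann--Roch, each coefficient of the integrand is therefore
a sum of classes pushed forward from products $\zeta'\zeta''$, with
$\zeta'$ and $\zeta''$ $p$-tautological on $Y'\times C^{k+m}$ and
$Y''\times C^{k+m}$. So the right-hand side lies in $R_p(C^m)$.
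\end{proof}

\begin{lem}\label{good}
Every $Y(\alpha,\ep)$ with $\alpha$ admissible is good.
\end{lem}

\begin{proof}
Consider chains $E_{-1}\to E_0\to E_1\to\cdots$ with $\rk E_{-1}\le1$, and
call them {\em framed} if $\rk E_{-1}=1$. After reindexing, every chain is
an unframed one. We use induction on $n=\sum_{i\ge0}\rk E_i$.

If $n=0$ the moduli space is a component of $\Pic C$. Twisting by a
multiple of $p$, we may assume that the degree is $N>2g-2$. The map
$C^N\to\Pic^NC$ pushes $(\sum p_a)^{N-g}$ forward to $N!$ times the
fundamental class. The first Chern class of the universal line bundle pulls
back to an element of $R_p(C^{N+1})$. Hence $\Pic^NC$ is good.

Let $n\ge1$, and take the framed case first. Fix $\alpha_i$ for $i\ge0$,
and vary $t=\alpha_{-1}$. Let $t_0$ be the value at which $E_{-1}$ has the
same slope as the unframed subchain $E_{\ge0}$. Let $\ep_{-1}$ be the weight
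of $E_{-1,p}$, and $\bar\ep$ the mean of the other weights. If $t<t_0$, or
if $t=t_0$ and $\ep_{-1}<\bar\ep$, then $E_{\ge0}$ is destabilizing and the
moduli space is empty.

For $t\gg0$, the saturated subchain generated by $E_{-1}$ is destabilizing
unless it is the whole chain. So the moduli space is empty, or it
parametrizes chains of line bundles
$E_i=E_{-1}(D_0+\dots+D_i)$ with each $D_i$ effective. It is then the
product of a component of $\Pic C$ with symmetric powers of $C$. Pulling
back to ordinary powers of $C$ and using the case $n=0$, we see that it is
good.

As $t$ decreases, the moduli space changes only at a discrete set of
rational values. At such a value $t_1$, the moduli spaces for $t$ slightly
larger and slightly smaller coincide with those for $t_1$ with
$\ep_{-1}\gg0$ and $\ep_{-1}\ll0$. Thus every remaining moduli space can be
reached from $t\gg0$ by finitely many crossings of the kind in Lemma
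\ref{wall}, staying in the half-space $\ep_{-1}>\bar\ep$ if $t=t_0$. At
none of these crossings does $E_{-1}$ alone occur as a stable factor. So
both factors have smaller $n$, and the framed case follows by induction.

Finally let $Y=Y(\alpha,\ep)$ be unframed, indexed so that $E_0\neq0$. Add
a framing of very negative degree. Then $t_0$ is admissible, and for the
chains in $Y$ we have $H^1(E_{-1}^*\otimes E_0)=0$ and
$H^0(E_{-1}^*\otimes E_0)\ne0$. Take $t=t_0$, with $\ep_{-1}$ slightly
larger than $\bar\ep$. A framed chain is then stable if and only if
$E_{\geq0}$ is $\ep$-stable and $E_{-1}\to E_0$ is nonzero. The framed
moduli space $\hat Y$ is therefore a projective bundle over the product of
$Y$ with a component of $\Pic C$. Both a relative hyperplane class and a
theta class on that component are $p$-tautological. Multiplying by their
top powers turns any push-forward from $Y$ into a nonzero multiple of one
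from $\hat Y$. Since $\hat Y$ is good, so is $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{integral}]
The parameter in Theorem \ref{bb} is not critical, so it can be moved to a
nearby admissible $\alpha$ without changing $F$. Then $Y(\alpha,\ep)$ is a
product of flag bundles over $F$. Let $\zeta$ be tautological on
$F\times C^m$. Multiplying it by the Vandermonde classes of the flags and
applying Lemma \ref{good}, we find that $\eta=\pr_*\zeta$ lies in
$R_p(C^m)$. This holds for every $p$.

It remains to remove $p$. For each $p$, the class $\eta$ is the restriction
to $\{p\}\times C^m$ of an element $\Psi$ of $R(C\times C^m)$. This ring is
countable, so one $\Psi$ serves for uncountably many $p$. The set of $p$ for
which $\Psi|_p=\eta$ is a countable union of closed subsets of $C$
\cite[Ch.~3]{voisinbook}, so it is all of $C$. Averaging over a canonical
divisor gives $\eta=\pi_*(e\,\Psi)\in R(C^m)$.
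\end{proof}

\section{Relations on the powers of the curve}\label{curve}

Let $G$ be the symplectic group of $H^1(C)$. By the first fundamental
theorem of invariant theory, the image of $R(C^k)$ in cohomology is
$H^*(C^k)^G$. The kernel is described by an argument of Tavakol
\cite{tav} (see also \cite{flv}), which we recall in the form needed here.

\begin{lem}\label{tavakol}
Every homologically trivial element of $R(C^k)$ lies in $J(C^k)$.
\end{lem}

\begin{proof}
Pushing $e_1\Gamma$ forward along the first factor gives $\Phi$. So the
pull-backs of both $\Gamma$ and $\Phi$ lie in the ideal $J(C^k)$. Put
$\delta_{ab}=\Delta_{ab}-e_a-e_b$. Modulo $J(C^k)$, for distinct indices,
$$e_a^2=0,\qquad \delta_{ab}e_a=0,\qquad
\delta_{ab}^2=-2g\,e_ae_b,\qquad \delta_{ab}\delta_{ac}=\delta_{bc}e_a.$$
Hence $R(C^k)$ is spanned, modulo $J(C^k)$, by monomials in the $e_a$ and
$\delta_{ab}$ in which no index is repeated.

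The class of such a monomial lies in the K\"unneth component determined by
which indices occur in an $e$ and which in a $\delta$. Within one
component, the second fundamental theorem \cite{dcp} shows that the linear
relations are spanned by multiples of $\sum\prod\delta_{ab}$, the sum being
over all perfect matchings of $2g+2$ indices. This sum is a cycle on
$\Sym^{2g+2}\h^1$, so it vanishes by Theorem \ref{kimura}(i).
\end{proof}

\section{Proof that the Ceresa cycle is the only obstruction}\label{lift}

We treat the fixed components first, and then assemble them.

\begin{lem}\label{fixed}
The K\"unneth components of the classes $\ch(\E_i)\exp(-z)$ generate
$H^*(F)$. Every homologically trivial tautological class on $F\times C^m$
lies in $J(F\times C^m)$.
\end{lem}

\begin{proof}
We use Beauville's formula for the diagonal \cite{b2}. On $F\times F$, the
direct image of \eqref{complex} is represented by a map of vector bundles
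$U^0\to U^1$, with $\rk U^1-\rk U^0=\dim F-1$. By stability its degeneracy
locus is the diagonal, along which the kernel has rank 1. So by Porteous's
formula the class of the diagonal is $c_{\dim F}(U^1-U^0)$. Because of the
rank, this class is unchanged when $U^1-U^0$ is tensored by a line bundle.
By Grothendieck--Riemann--Roch it is therefore of the form
$\sum_\nu\pr_*(\sigma_\nu\,\sigma'_\nu)$, where $\sigma_\nu$ and
$\sigma'_\nu$ are tautological classes on $F\times C^{k_\nu}$, pulled back
from the two copies of $F$.

This proves the first statement. It also shows that any class $\zeta$ on
$F\times C^m$ satisfies
$$\zeta=\sum_\nu\pr_*(\sigma'_\nu\,\eta_\nu),\qquad
\eta_\nu=\pr_*(\sigma_\nu\,\zeta)\in\CH^*(C^{k_\nu+m}).$$
If $\zeta$ is tautological and homologically trivial, then so is
$\eta_\nu$, by Proposition \ref{integral}. Now apply Lemma \ref{tavakol}.
\end{proof}

Define $J_T$ in the same way as $J$, but with $Z$ an equivariant class.

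\begin{lem}\label{glue}
Let $\zeta\in\CH^*_T(\HH_d\times C^m)$ restrict into $J(F\times C^m)[u]$
for every $F$. Then $\zeta\in J_T(\HH_d\times C^m)$.
\end{lem}

\begin{proof}
Order the connected fixed components as in Theorem \ref{bb}. Let $U_n$ be
the product of $C^m$ with the union of the first $n$ attracting sets. The
hypothesis is not affected by subtracting elements of $J_T$. So by
induction it suffices to assume that $\zeta$ vanishes on $U_{n-1}$, and to
correct it so that it vanishes on $U_n$.

Let $F$ be the $n$th component. On $U_n$ we have $\zeta=i_*\eta$, where $i$
is the inclusion of $W_F\times C^m$ and
$$\eta\in\CH^*_T(W_F\times C^m)=\CH^*(F\times C^m)[u].$$
The restriction of $\zeta$ to $F\times C^m$ is $\eta$ times the equivariant
Euler class of the normal bundle of $W_F$. This Euler class is a polynomial
in $u$ whose leading coefficient is a nonzero constant. So it is not a
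zero-divisor modulo $J(F\times C^m)[u]$, and hence $\eta=\pr_*(Z\Gamma)$
for some equivariant class $Z$. Extend $i_*Z$ from $U_n\times C^3$ to a
class $\bar Z$ on $\HH_d\times C^m\times C^3$, and subtract
$\pr_*(\bar Z\Gamma)$ from $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}{\rm(a)}]
The universal bundle is $T$-equivariant, so \eqref{kappa} defines an
equivariant class $\ka$. Its restriction to each $F\times C$ is a power
series in $u$ with tautological coefficients.

Let $B$ be the free graded-commutative $\Q[u]$-algebra on one copy of
$H^*(C)$ for each $j\ge1$, graded like the K\"unneth components of $\ka_j$.
By Theorems \ref{markman} and \ref{bb}, these components define a
surjection $q:B\to H^*_T(\HH_d)$. The group $G$ acts on $B$, and the action
is completely reducible.

We claim that $\ker q$ is preserved by $G$. By Theorem \ref{bb}, Lemma
\ref{fixed} and Poincar\'e duality, an element lies in $\ker q$ if and only
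if its restriction to each $F$ pairs to zero with all products of the
generators of $H^*(F)$. These pairings are multilinear forms on $H^*(C)$.
By Proposition \ref{integral} they are given by classes in the rings
$R(C^k)$, so they are $G$-invariant. The claim follows.

The invariants of $B\otimes H^*(C^m)$ are exactly the elements represented
by tautological expressions on $C^m$ with coefficients extended to $\Q[u]$.
Suppose that $\tau(\ka)$ vanishes in ordinary cohomology. Then the
invariant element represented by $\tau$ lies in
$(\ker q+uB)\otimes H^*(C^m)$. By complete reducibility, there is a
tautological expression $\tau'$ over $\Q[u]$ such that the equivariant cycle
$$\zeta=\tau(\ka)-u\,\tau'(\ka)$$
vanishes in equivariant cohomology.

The restriction of $\zeta$ to each $F\times C^m$ is then a polynomial in
$u$ whose coefficients are tautological and homologically trivial. By
Lemmas \ref{fixed} and \ref{glue}, $\zeta\in J_T(\HH_d\times C^m)$.
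Forgetting the action gives $\tau(\ka)\in J(\HH_d\times C^m)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}{\rm(b)}]
If $\Gamma=0$ then $J=0$, which gives the first assertion. Let $\tau$ be any
relation. Enlarge the sum in \eqref{surj} so that it includes every
sequence $(j_1,\dots,j_k)$ occurring in $\tau$. The coefficients of $\tau$
then form a vector $v$ of cycles with $q_0v=0$.

Since $\ker q+uB$ is preserved by $G$, so is the kernel of $q_0$ on
cohomology. Choose a $G$-equivariant projector onto this kernel, preserving
degrees. It is the class of a matrix $\Pi$ of tautological correspondences,
and $\Pi^2=\Pi$ by Lemma \ref{tavakol}. The columns of $\Pi$ are
tautological expressions whose values vanish in cohomology, so $q_0\Pi=0$ by
part (a). On the image of $1-\Pi$, the morphism $q_0$ is bijective on
cohomology, hence an isomorphism by Theorem \ref{kimura}(ii). Therefore
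$v=\Pi v$, which exhibits $\tau$ in the required form.
\end{proof}

\section{Some relations that do not lift}\label{fail}

\begin{proof}[Proof of Theorem \ref{main2}{\rm(c)}]
If $\Gamma\ne0$ then $C$ is not hyperelliptic, so $g\ge3$. Pushing $\Gamma$
forward along any factor gives $0$, and doing so after multiplying by $e$
gives $\Phi$. Likewise $\Phi$ is killed by both operations. So $\Phi$ is a
cycle on $\Sym^2\h^1$, and
$$\Gamma=\Gamma'+\Phi_{12}+\Phi_{13}+\Phi_{23},$$
where $\Gamma'$ is a cycle on $\Sym^3\h^1$. At least one of $\Phi$ and
$\Gamma'$ is nonzero.

The product $\ka_2(1)\cdots\ka_2(k)$ defines a morphism
$(\Sym^k\h^1)(-k)\to\h(\HH_d)$. Its realization is the map
$\Lambda^kH^1(C)\to H^{3k}(\HH_d)$ given by multiplying the K\"unneth
components of $\ka_2$ in $H^3$. We check that this is injective for $k=2$
and $3$.

If $r\ge3$, restrict to the moduli space of stable bundles. The unstable
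Harder--Narasimhan strata have codimension at least $(r-1)(g-1)+1\ge5$. So
by \cite{ab} there are no relations below degree 10.

If $r=2$, use the main theorem of \cite[\S2]{ht}, with its notation. It
reduces injectivity to the statements that $1$ lies in neither $I^{g-2}_2$
nor $I^{g-3}_3$, and that $\gamma$ lies in neither $I^g_0$ nor
$I^{g-1}_1$. For $g\ge3$, the defining inequalities show that the
generators of the first two ideals have positive degree, and that those of
the last two have degree greater than that of $\gamma$.

By Theorem \ref{kimura}(ii), the two morphisms are injective on Chow
groups. So one of the tautological expressions $(\Phi;2,2)$ and
$(\Gamma';2,2,2)$ has a nonzero value. These values have codimension 4 and
5, and both are homologically trivial.
\end{proof}

The Beauville--Voisin conjecture \cite{b3,voisin} predicts that on a
projective irreducible symplectic variety, every cohomological relation
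between divisors and Chern classes holds in the Chow ring. Let $\M$ be the
moduli space of stable rank 2 Higgs bundles with fixed determinant of odd
degree and trace-free Higgs field. It is simply connected and symplectic,
though not projective.

\begin{prop}
The class $12(2g-2)\ch_4(T\M)-\ch_2(T\M)^2$ is homologically trivial. It
vanishes in $\CH^4(\M)$ if and only if $\Phi=0$. In particular, it is
nonzero for a very general curve of genus at least $4$.
\end{prop}

\begin{proof}
Put $\beta=-c_2(\End\E)\in\CH^2(\M\times C)$. Then
$\ch(\End_0\E)=3+\beta+\beta^2/12+\cdots$. The deformation complex and
Grothendieck--Riemann--Roch give $\ch(T\M)=\pi_*(K\ch(\End_0\E))$. So the
class in question is
$$(2g-2)^2\bigl(\pi_*(e\beta^2)-\pi_*(e\beta)^2\bigr)
=(2g-2)^2\,\pr_*\bigl(\Phi\,\beta(1)\beta(2)\bigr).$$
This is homologically trivial, and it vanishes if $\Phi$ does.

Suppose that $\Phi\ne0$, so that $g\ge3$, and restrict to the moduli space
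$\N\subset\M$ of stable bundles. Theorem \ref{kimura}(ii) applies to
$\h(\N)$ by \cite{db}, and $\beta$ induces an injection
$\Lambda^2H^1(C)\to H^6(\N)$ by \cite{kn}. So the restricted class is
nonzero, as in the previous proof. Finally, $\Phi\neq0$ for a very general
curve of genus at least 4, by Green and Griffiths \cite{gg}.
\end{proof}

\section{Relationship with other papers}\label{other}

The argument of \S\ref{homog} works equally well in cohomology. There it
gives a common algebraic proof of the homogeneity that follows from
Shende's calculation of weights \cite{shende}, and of the independence of
the degree proved by de Cataldo, Maulik, Shen and Zhang \cite{dcmsz}.

Two of its ingredients come from the proofs of $P=W$. The passage to a
generic residue, and the way back through the Vandermonde class, are those
of Hausel, Mellit, Minets and Schiffmann \cite{hmms}. Lattice symmetries at
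a moving point belong to Yun's global Springer theory \cite{yun}, which was
applied to $P=W$ by Maulik and Shen \cite{ms}. The step taken here is to
interpolate the lattice action polynomially. Its values then change the
degree, and its derivative is the grading operator.

Hoskins and Pepin Lehalleur \cite{hpl2} proved that the motive of $\HH_d$
is independent of $d$. Maulik, Shen and Yin \cite{msy} proved this relative
to the Hitchin base, together with a motivic decomposition theorem. Theorem
\ref{main1} adds compatibility with products, but only for the absolute
motive. More recently they have constructed multiplicative decompositions
of sheaves, also by means of a derivation, for Lagrangian fibrations in
compactified Jacobians of integral curves \cite{msy2}. We do not know
whether the decomposition of Corollary \ref{cor1} comes from one over the
Hitchin base, since Lemma \ref{compare} uses the $T$-action globally.

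The reduction to symmetric powers in \S\ref{chains} follows Thaddeus's
treatment of stable pairs \cite{pairs}. The use of auxiliary flags to make
all walls simple follows Mochizuki \cite{moch} and Joyce \cite{joyce}.
Wall-crossing for chains was used to study their motives in
\cite{gphs,hpl}. For the curve itself, the link between the Gross--Schoen
cycle and the injectivity of the tautological ring is due to Tavakol
\cite{tav} and to Fu, Laterveer and Vial \cite{flv}. Theorem \ref{main2}
shows that passing to Higgs bundles, of any rank, introduces no further
obstruction.

\end{document}
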